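\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{limitthm}{Theorem \ref{thmLimit}}
\newtheorem*{trivthm}{Theorem \ref{thmTrivial}}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\G}{\Gamma}
\newcommand{\back}{\backslash}\newcommand{\e}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tor}{tor}\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

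\begin{document}
\title[The limit formula for torsion]{The limit formula for torsion on non-compact locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a cocompact arithmetic group with strongly acyclic coefficients,
Bergeron and Venkatesh showed that the alternating product of the orders of
the torsion subgroups of cohomology is given asymptotically by $L^2$-torsion.
We prove their limit formula, with the exact constant, for non-cocompact
groups of arbitrary $\QQ$-rank. It holds along every cofinal tower of
principal congruence subgroups and along a set of levels of density one. The
proof has two steps. The first is an approximation theorem for Reidemeister
torsion, valid for every Farber sequence. The second is a bound for the
regulators of Eisenstein cohomology which makes no use of Eisenstein series or
$L$-values. For trivial coefficients we prove the upper half of the
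Bergeron--Venkatesh conjecture for $\SL_3(\ZZ)$, with the conjectured constant.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a connected semisimple $\QQ$-group of positive $\QQ$-rank, let
$D=G(\RR)/K$ be its symmetric space, of dimension $d$, and let $\G\subset
G(\QQ)$ be an arithmetic subgroup. Let $E$ be an algebraic representation of
$G$ defined over $\QQ$ and $\Lambda\subset E$ a $\G$-stable lattice. Call $E$
\emph{strongly acyclic} if no irreducible constituent $V$ of $E_\CC$ satisfies
$V^*\cong\overline V$. In the language of Saper \cite{Saper}, this says that the
middle weighted cohomology of $E$ has empty micro-support, so that by his
vanishing theorem it is zero for every subgroup of finite index. This paper
measures what is left over $\ZZ$. For $\G'\subset\G$ torsion-free of finite
index set
\[
\tor(\G')=\sum_q(-1)^{q+1}\log\#H^q(\G';\Lambda)_{\tors}\ .
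\]
Let $t^{(2)}(E)$ be the $L^2$-torsion per unit volume of $D$ with coefficients
in $E$; see \eqref{eqLtwo}. If $\rank G-\rank K=1$, then strongly acyclic $E$
exist and $(-1)^{(d-1)/2}t^{(2)}(E)>0$; otherwise $t^{(2)}(E)=0$
\cite[Prop.~5.2, \S8.1]{BV}. Write $\G(\ell)$ for the principal congruence
subgroup of level $\ell$ and $\omega(\ell)$ for the number of primes dividing
$\ell$. Our main result is

\begin{limitthm}
Let $G$ be simply connected and almost $\QQ$-simple, let $\G$ be a congruence
subgroup, and let $E$ be strongly acyclic. There are $C$, $c>0$ such that for all
$\ell\ge3$
\[
\Bigl|\frac{\tor(\G(\ell))}{\vol(\G(\ell)\back D)}-t^{(2)}(E)\Bigr|
\le Ce^{-c\,\omega(\ell)}\ .
\]
\end{limitthm}

The ratio therefore tends to $t^{(2)}(E)$ along every sequence of levels which
is cofinal for divisibility. By the Hardy--Ramanujan theorem it also does so
along a set of levels of density one. The limit is nonzero, for example, for
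$\SL_4(\ZZ)$ acting on $\ZZ^4$, and for the spin groups of isotropic quadratic
forms of signature $(p,q)$ with $p\ge3$ and $pq$ odd.

The same methods give one inequality for trivial coefficients.

\begin{trivthm}
Let $\G\subset\SL_3(\ZZ)$ be neat and of finite index, and let $(\G_n)$ be a
sequence of distinct subgroups of finite index in $\G$. Then
\[
\limsup_{n\to\infty}\frac{\log\#H_2(\G_n;\ZZ)_{\tors}}{\vol(\G_n\back D)}
\le t^{(2)}(\QQ)\ .
\]
\end{trivthm}

Equality is what the conjecture of Bergeron and Venkatesh predicts.

For anisotropic $G$ the limit formula is due to Bergeron and Venkatesh
\cite{BV}. In the non-compact case the results in the literature on the size of
torsion in the middle degrees concern $\QQ$-rank one: see Pfaff \cite{Pfaff},
Raimbault \cite{Raimbault}, M\"uller and Rochon \cite{MRone,MRtwo}, and Berland
\cite{Berland}. There the regulators of Eisenstein classes either cause a loss
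in the constant or require separate arithmetic input. In higher rank, Matz and
M\"uller \cite{MM} proved an approximation theorem for a regularized analytic
torsion, but did not compare it with integral cohomology. Ab\'ert, Bergeron,
Fr\k aczyk, and Gaboriau \cite{ABFG} showed that torsion is small in degrees
below the $\QQ$-rank. The model for Theorem~\ref{thmTrivial} is L\^e's
inequality for $3$-manifolds \cite{Le}.

The paper has three parts, which we now describe.

\subsection{Truncation}
(\S\S\ref{sectExhaustion}--\ref{sectHeat})\ \
We never define analytic torsion on the non-compact space. As in \cite{Saper},
we work on a compact domain which is a deformation retract of it. We construct
such domains $D_r$ with geometry bounded uniformly in the height $r$, and apply
the Cheeger--M\"uller theorem to $\G'\back D_r$. Up to time $r$ the heat trace
there is close to that of $D$. A similar exhaustion of hyperbolic manifolds was
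used by L\"uck and Schick \cite{LS}.

\subsection{Small eigenvalues}
(\S\S\ref{sectComplexes}--\ref{sectVanishing})\ \
Truncation destroys the spectral gap. However, the gap on the complete space
makes the cochain complex a homotopy retract of that of the boundary, with
bounds independent of $\G'$. The boundary is built from circles, so it can be
replaced by an integral complex of small rank; this is a form of the rebuilding
method of \cite{ABFG}. Integrality then bounds the product of the small
eigenvalues from below.

\subsection{Torsion}
(\S\S\ref{sectApproximation}--\ref{sectTrivial})\ \
Parts I and II give an approximation theorem for Reidemeister torsion,
Theorem~\ref{thmApprox}, which needs no congruence hypothesis. It involves
regulators. Theorem~\ref{thmRegulator} bounds these by the dimension of the
non-cuspidal part of $\RR[\G/\G']$, using the Stuhler--Grayson filtration of a
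lattice. That a cuspidal representation at one prime removes the boundary is
familiar from the simple trace formula. What we use is that almost all of the
regular representation is cuspidal at some prime when $\omega(\ell)$ is large.

\subsection{What is not proved}
Theorem~\ref{thmLimit} says nothing precise when $\omega(\ell)$ stays bounded,
for instance for prime levels. There Theorem~\ref{thmApprox} reduces the limit
formula to an estimate for regulators which we do not have. As in \cite{BV}, we
do not separate the degrees in general. We obtain no lower bound for trivial
coefficients.

\subsection{Notation}
\label{ssectNotation}
Fix a neat normal subgroup $\G_1\subset\G$ of finite index. Throughout,
$\G'\subset\G$ is torsion-free of finite index $N$. Put $X'=\G'\back D$, so that
$\vol X'$ is a fixed multiple of $N$, and $b_q=\dim H^q(\G';E)$. The constants
$C$, $c>0$, and those implied by $\ll$ and $O$, are independent of $\G'$ and of
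the parameter $r$. They may change from line to line.

Let $x_0\in D$ be the base point and $|\gamma|=\dist(x_0,\gamma x_0)$. The number
of $\gamma\in\G$ with $|\gamma|\le R$ is $\ll e^{CR}$. Let $\fix(\gamma)$ be the
number of fixed points of $\gamma$ on $\G/\G'$, and
\[
f(R)=\max\{\,\fix(\gamma)/N\mid \gamma\ne1,\ |\gamma|\le R\,\}\ .
\]
A sequence of subgroups is \emph{Farber} if $f(R)\to0$ for every $R$. We write
$O(\e)$ for a quantity bounded by
\[
C\bigl(e^{-cr}+e^{Cr}f(Cr)\bigr)
\]
for some such constants. Thus $r\,O(\e)=O(\e)$.

Give $E_\RR$ an admissible inner product for which $\Lambda$ has covolume one.
The formula $h_{gx_0}(v)=|g^{-1}v|^2$ defines an invariant metric on the flat
bundle $D\times E_\RR$, and $\Lambda$ has covolume one in every fiber. Let
$k_q(t)$ be the pointwise trace of the heat kernel on $E$-valued $q$-forms on
$D$. Then
\begin{equation}\label{eqLtwo}
t^{(2)}(E)=\frac12\sum_q(-1)^qq\,\frac d{dz}\Big|_{z=0}
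\frac1{\Gamma(z)}\int_0^\infty k_q(t)\,t^{z-1}\,dt\ ,
\end{equation}
where the integrals over $(0,1]$ and $[1,\infty)$ are continued separately.

In cochain complexes we instead declare a fixed basis of $\Lambda$ to be
orthonormal. The \emph{regulator} $R^q$ of a complex of Euclidean lattices is the
covolume of the image of integral cohomology in real cohomology, the latter having
the quotient norm. Fix a resolution $F_\bullet$ of $\ZZ$ by finitely generated
free $\ZZ\G$-modules with bases. If $\Sigma$ is a Euclidean lattice on which $\G$
acts by isometries, $R^q(\Sigma)$ denotes the regulator of
$\Hom_\G(F_\bullet,\Lambda\otimes\Sigma)$. We put $R^q(\G')=R^q(\ZZ[\G/\G'])$,
the cosets being orthonormal. By Shapiro's lemma this complex computes
$H^*(\G';\Lambda)$.

\specialsection*{Part I. Truncation}

\section{An Exhaustion with Bounded Geometry}
\label{sectExhaustion}
Exhaustion functions with no critical points near infinity go back to
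Raghunathan \cite{Rag}. We need one with uniform bounds.

\subsection{}
Let $S$ be a maximal $\QQ$-split torus in a minimal parabolic $\QQ$-subgroup
$P_0$. We may assume that $S$ is stable under the Cartan involution at $x_0$. Fix
a faithful $\QQ$-representation $V$ of dimension $n$, a $\G$-stable lattice
$V_\ZZ$, and an admissible inner product on $V_\RR$. The weight spaces $V_\mu$ of
$S$ are then orthogonal. Define a $\G$-invariant function on $D$ by
\[
\phi(gx_0)=\log\sum_{0\ne v\in V_\ZZ}|g^{-1}v|^{-2n}\ ,
\]
and put $D_r=\{\phi\le r\}$.

\begin{lem}\label{lemPhi}
The covariant derivatives of $\phi$ of each positive order are bounded. There is
$r_0\ge2$ such that $|d\phi|\ge c$ on $\{\phi\ge r_0-2\}$ and such that, for
$r\ge r_0$, every $\G$-orbit in $D_r$ comes within distance $Cr$ of $x_0$.
Moreover $\vol(\G\back\{\phi\ge r\})\ll e^{-cr}$.
\end{lem}

\begin{proof}
Each term $u$ of the sum satisfies $|\nabla^ju|\ll_j u$ uniformly, and hence so
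does the sum. This gives the first assertion.

By reduction theory \cite{Borel}, every $\G$-orbit contains a point $gx_0$ with
$g=\xi p\exp H$. Here $\xi$ lies in a fixed finite subset of $G(\QQ)$, $p$ lies in
a fixed compact subset of $P_0(\RR)$, and $H$ lies in the closed dominant chamber
of $S$. Let $m=\max_\mu\mu(H)$, so that $m\asymp|H|$. For $a\in\RR$ let $V_{\ge a}$
be the sum of the $V_\mu$ with $\mu(H)\ge a$. These subspaces are defined over
$\QQ$, are stable under $P_0$, and belong to a finite list.

The subspace $\xi V_{\ge m}$ contains a nonzero lattice vector of bounded length.
It follows that the minimum of the lattice $g^{-1}V_\ZZ$ is $\asymp e^{-m}$. So
this lattice has $\ll(ye^m)^n$ nonzero vectors of length at most $y$, and
\begin{equation}\label{eqTail}
\sum_{|g^{-1}v|\ge y}|g^{-1}v|^{-2n}\ll e^{nm}y^{-n}\ .
\end{equation}
In particular $\phi(gx_0)=2nm+O(1)$. This gives the assertion on distances. It
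also gives the assertion on volumes, since on a Siegel set the measure is
$\ll e^{-2\rho(H)}dH\,dp$ and $\rho(H)\gg|H|$.

Now differentiate at $t=1$ along the geodesic $\xi p\exp(tH)x_0$, which has speed
$|H|$. The logarithmic derivative of the term indexed by $v$ is $2n$ times a
convex combination of the $\mu(H)$, where $\mu$ runs over the weights occurring in
$p^{-1}\xi^{-1}v$. It is always $O(m)$, and it is at least $nm$ if
$\xi^{-1}v\in V_{\ge m/2}$. For any other $v$, the image of $p^{-1}\xi^{-1}v$ in
$V/V_{\ge m/2}$ has length $\gg1$, so $|g^{-1}v|\gg e^{-m/2}$. By \eqref{eqTail}
these $v$ account for a fraction $O(e^{-nm/2})$ of the sum. Hence the derivative of
$\phi$ is $\gg|H|$ when $m$ is large.
\end{proof}

\subsection{}
\label{ssectMetric}
From now on $r\ge r_0$. Let $\psi_t$ be the flow of $\nabla\phi/|\nabla\phi|^2$ on
$\{\phi\ge r_0-2\}$. This vector field has bounded derivatives. The flow retracts
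$D$ onto $D_r$, so $M'=\G'\back D_r$ is a compact manifold with boundary and a
classifying space for $\G'$.

Fix a smooth nondecreasing function $\chi$ which is $0$ on $(-\infty,-1]$ and $1$
on $[-\frac12,\infty)$. Near $\partial D_r$ put $\pi(x)=\psi_{r-\phi(x)}(x)$ and
$\chi_r=\chi(\phi-r)$. We give $D_r$ the Riemannian metric
\[
(1-\chi_r)\,ds^2+\chi_r\,(d\phi^2+\pi^*ds^2)\ ,
\]
and we give the fiber of $E$ at $x$ the metric $h_y$, where
$y=\psi_{\chi_r(x)(r-\phi(x))}(x)$. These data are $\G$-invariant. They are
unchanged on $D_{r-1}$ and are products on $\{\phi\ge r-\frac12\}$, and $\Lambda$
still has covolume one. By Lemma~\ref{lemPhi} they are uniformly quasi-isometric
to the original data. Moreover the double of $D_r$, with the doubled flat bundle,
has bounded geometry uniformly in $r$.

\begin{lem}\label{lemStretch}
There is a $\G$-equivariant diffeomorphism $D_{r_0}\to D_r$, equivariantly
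homotopic to the inclusion, which distorts both metrics by at most $e^{Cr}$.
\end{lem}

\begin{proof}
Take $x\mapsto\psi_{(r-r_0)\chi(\phi(x)-r_0)}(x)$. By Gronwall's inequality this map
and its inverse have derivative at most $e^{Cr}$. It moves points a distance $O(r)$,
so it changes $h$ by at most $e^{Cr}$.
\end{proof}

\section{The Heat Trace}
\label{sectHeat}

\subsection{}
\label{ssectKernel}
We use three standard facts about the heat kernel $p_t(x,y)$ of the Laplacian of a
metrized flat bundle on a complete manifold of bounded geometry. They follow from
finite propagation speed and local elliptic estimates \cite{CGT}, \cite[\S2]{LS}.
The constants depend only on the bounds for the geometry.
\begin{enumerate}
\item For all $t>0$, $|p_t(x,y)|\ll\max(1,t^{-d/2})e^{-c\dist(x,y)^2/t}$.
\item If two sets of data agree on a ball of radius $R\ge1$ about $x$, their
kernels at $(x,x)$ differ by $O(e^{-cR^2/t})$ for all $t>0$.
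\item As $t\to0$, $\tr p_t(x,x)$ has the usual expansion, uniformly in $x$.
\end{enumerate}

For a function $\theta$ on $(0,r]$, let $\|\theta\|_r$ be the infimum of the $A$
with the following properties: $|\theta|\le A$ on $[1,r]$, and there are
$|a_j|\le A$ such that $|\theta(t)-\sum_{j=0}^da_jt^{-j/2}|\le At^{1/2}$ on $(0,1]$.
Set
\[
Z_r(\theta)=\frac d{dz}\Big|_{z=0}\frac1{\Gamma(z)}\int_0^r\theta(t)t^{z-1}dt\ ;
\qquad\text{then}\quad |Z_r(\theta)|\ll r\|\theta\|_r\ .
\]
Let $\Delta_q$ be the Laplacian on $E$-valued $q$-forms on $M'$, with absolute
boundary conditions, and let $\theta_q(t)=\operatorname{Tr}e^{-t\Delta_q}$.

\begin{prop}\label{propHeat}
For any $E$ we have $\|\theta_q-\vol(X')k_q\|_r=N\,O(\e)$.
\end{prop}

\begin{proof}
Let $p_t$ be the kernel on the double of $D_r$ and $\iota$ the reflection. The
absolute kernel on $D_r$ is $p_t(x,y)+p_t(x,\iota y)\iota$, and it satisfies (1)
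with the distance of $D$. The kernel on $M'$ is obtained by summing over $\G'$. Let
$\mathcal F$ be a fundamental domain for $\G$ in $D_r$ lying within distance $Cr$
of $x_0$.

Consider first $\gamma=1$. A point with $\phi\le r/2$ is at distance $\gg r$ from
the region where the data were changed. By (1) and (2), the trace of the kernel at
such a point differs from $k_q(t)$ by $O(e^{-cr^2/t})$, and
$\|e^{-cr^2/t}\|_r\ll e^{-c'r}$. The region $\phi>r/2$ has volume $\ll Ne^{-cr}$ in
$X'$, and so does $\partial M'$. On this region $k_q$ and $\tr p_t(x,x)$ have bounded
$\|\cdot\|_r$, by (1) and (3). The reflected term is $O(e^{-c/t})$ except in the
product collar. There, up to the same error, it is a combination of heat kernels
of $\partial D_r$ multiplied by $t^{-1/2}e^{-u^2/t}$, where $u$ is the distance to
the boundary. Integrating over $u$ and applying (3) to $\partial D_r$, we find that
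its contribution also has $\|\cdot\|_r\ll Ne^{-cr}$.

The terms with $\gamma\neq1$ are bounded by a constant times
\[
\sum_{1\ne\gamma\in\G}\fix(\gamma)\,\sup_{x\in\mathcal F}\
\max(1,t^{-d/2})\,e^{-c\dist(x,\gamma x)^2/t}\ .
\]
Fix a large constant $A$. If $|\gamma|>Ar$, then $\dist(x,\gamma x)\ge|\gamma|/2$,
and $|\gamma|^2/t\ge A|\gamma|$ for $t\le r$. So these $\gamma$ contribute
$\ll Ne^{-r}\min(1,t^{1/2})$.

There are at most $e^{Cr}$ elements with $|\gamma|\le Ar$, and for them
$\fix(\gamma)\le Nf(Ar)$. Only elements of infinite order matter, since $\G'$ is
torsion-free. At most $e^{Cr}$ elements of $\G$ move a given $x\in\mathcal F$ a
distance at most $1$. Considering the powers of $\gamma$, we get
$\dist(x,\gamma x)\ge e^{-Cr}$. These $\gamma$ therefore contribute
$\ll Nf(Ar)e^{Cr}\min(1,t^{1/2})$.
\end{proof}

\subsection{The Cheeger--M\"uller theorem}
Put $I_q=\int_r^\infty(\theta_q(t)-b_q)\,dt/t$. The analytic torsion of $M'$ is
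given by
\begin{equation}\label{eqT}
\log T(M')=\frac12\sum_q(-1)^qq\,\bigl(Z_r(\theta_q-b_q)+I_q\bigr)\ .
\end{equation}
Let $R^q_{\mathrm{an}}$ be the covolume of the image of $H^q(M';\Lambda)$ in the space
of harmonic forms. The metrics are products near the boundary and $\Lambda$ has
covolume one in every fiber. In this situation analytic and Reidemeister torsion
agree, up to a universal multiple of $\rank\Lambda\cdot\chi(\partial M')$ in the
logarithm. This is due to Cheeger and M\"uller \cite{Cheeger,Muller} for closed
manifolds, and to Br\"uning and Ma \cite[Thm.~0.1]{BM} in the form just stated. We
have $\chi(\partial M')=0$ by Lemma~\ref{lemBuilt} below. Expressing Reidemeister
torsion as in \cite[\S2]{BV}, we obtain
\begin{equation}\label{eqCM}
\log T(M')=\tor(\G')+\sum_q(-1)^q\log R^q_{\mathrm{an}}\ .
\end{equation}

Finally, since $\int_r^\infty e^{-t\lambda}dt/t\le e^{-r\lambda}(1+\log^+(1/\lambda))$,
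for any $A>0$ we have
\begin{equation}\label{eqI}
0\le I_q\le(1+Ar)\,\theta_q(r)+\sum_{0<\lambda<e^{-Ar}}\log(1/\lambda)\ ,
\end{equation}
where $\lambda$ runs over the eigenvalues of $\Delta_q$.

\specialsection*{Part II. Small Eigenvalues}

\section{Complexes with Bounds}
\label{sectComplexes}

\subsection{}
Consider cochain complexes of real Hilbert spaces, and let $L\ge2$. We say that $A$
is \emph{$L$-dominated} by $B$ if there are chain maps $\alpha\colon A\to B$ and
$\beta\colon B\to A$ and a homotopy $1-\beta\alpha=dh+hd$, such that $\alpha$,
$\beta$, $h$ and the differentials all have norm at most $L$. If $\alpha\beta$ is
homotopic to $1$ with the same bound, we speak of an \emph{$L$-equivalence}. Both
relations are transitive once $L$ is replaced by a fixed power. An $L$-equivalence
distorts the quotient norm on cohomology by at most $L$.

An \emph{integral complex} is one whose terms are standard lattices $\ZZ^m$. An
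equivalence between integral complexes is \emph{integral} if all the maps are
integer matrices.

Call a Euclidean lattice \emph{balanced} if it has covolume one and each of its
sublattices, of any rank, has covolume at least one. The covolume of a sublattice is
at least the product of the covolumes of its intersection with a primitive
sublattice and of its image in the quotient. So extensions of balanced lattices are
balanced. In particular $\ZZ^m$ is balanced.

\begin{lem}\label{lemLattice}
Consider a complex of balanced lattices with $\|d\|\le L$. Let $Z^q$ be the lattice
of cocycles and $\bar B^q$ the saturation of the lattice of coboundaries. Then
$R^q=\covol Z^q/\covol\bar B^q$. Each of
\[
\covol Z^q\ ,\qquad\covol\bar B^{q+1}\ ,\qquad\#H^{q+1}_{\tors}\ ,\qquad
\det{}'d^q
\]
lies between $1$ and $L^{\rank d^q}$. Here $\det'$ is the product of the nonzero
singular values.
\end{lem}

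\begin{proof}
The formula for $R^q$ is immediate. The last of the four numbers is the product of
the other three \cite[\S2]{BV}. These three are at least $1$, and
$\det'd^q\le L^{\rank d^q}$.
\end{proof}

The next lemma combines integrality with a well-known argument of Gromov and
Shubin \cite{GS}.

\begin{lem}\label{lemSmall}
Let $A$ be $L$-dominated by an integral complex $B$. Suppose that
$(\ker d_A^q)^\perp$ has a basis of singular vectors for $d_A^q$, with singular values
$\sigma_1\le\sigma_2\le\cdots$. Then
\[
\sum_{\sigma_j<1/2L}\log(1/\sigma_j)\le4\rank(d^q_B)\log L\ .
\]
\end{lem}

\begin{proof}
Let $\sigma_j<1/2L$ and let $x$ lie in the span of the first $j$ singular vectors. Let
$y$ be the projection of $\alpha x$ to $(\ker d_B^q)^\perp$. Modulo $\ker d_A^q$ we have
$x\equiv\beta y+h\,dx$. Hence $\|x\|\le L\|y\|+\frac12\|x\|$, and
$\|dy\|=\|\alpha\,dx\|\le2L^2\sigma_j\|y\|$. By the minimax principle,
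$j\le\rank d_B^q$ and the $j$th nonzero singular value of $d_B^q$ is at most
$2L^2\sigma_j$. The nonzero singular values of $d^q_B$ are at most $L$ and their product
is at least $1$. So the product of any subset of them is at least $L^{-\rank d^q_B}$.
\end{proof}

\begin{lem}\label{lemCone}
For $i=1,2$ let $A_i$ be integrally $L$-equivalent to $B_i$. Let $a\colon A_1\to A_2$
be an integral chain map of norm at most $L$. Then the cone of $a$ is integrally
$L^C$-equivalent to the cone of $\alpha_2a\beta_1\colon B_1\to B_2$.
\end{lem}

\begin{proof}
The cone of $a\beta_1$ maps to both of these cones, by $(\beta_1,1)$ and by
$(1,\alpha_2)$. The cone of either map is a degreewise split extension of the cones
of two homotopy equivalences. The usual formulas contract the cone of a homotopy
equivalence, contract an extension of contractible complexes, and recover a homotopy
inverse from a contraction of the cone. All of them are universal polynomials with
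integer coefficients in the given maps.
\end{proof}

\section{The Boundary}
\label{sectBoundary}

\subsection{}
Fix a smooth triangulation of $M_1=\G_1\back D_{r_0}$ and lifts of its simplices. Let
$U$ be an orthogonal representation of $\G$ with finite image. Write $C(U)$, $C_c(U)$,
and $C_\partial(U)$ for the cochain complexes of $M_1$, of $(M_1,\partial M_1)$, and of
$\partial M_1$, with coefficients in $E_\RR\otimes U$. For $U=\RR[\G/\G']$ they are
integral complexes. A fixed matrix over $\ZZ\G_1$ acts on powers of $E_\RR\otimes U$ with
norm bounded independently of $U$. So a fixed homotopy equivalence of finite free
$\ZZ\G_1$-complexes gives $C$-equivalences for all $U$.

Say that a complex of $\ZZ\G_1$-modules is \emph{built from} a family of modules if, in
the derived category, it is obtained from them by finitely many shifts and cones. For a
parabolic $\QQ$-subgroup $P$ with unipotent radical $N_P$, put $\G_{N_P}=\G_1\cap N_P$.

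\begin{lem}\label{lemBuilt}
The chain complex of $\partial D_{r_0}$ is quasi-isomorphic to that of the rational Tits
building. It is built from the modules $\ZZ[\G_1/\G_{N_P}]$ with $P\ne G$. It is also built
from the modules $\ZZ[\G_1/\langle u\rangle]$ with $u\ne1$ unipotent.
\end{lem}

\begin{proof}
The sets $\G_1\back\{\phi\ge r\}$ form a fundamental system of neighborhoods of infinity in
$\G_1\back D$. So do the punctured collars of the Borel--Serre boundary. Within each system
the inclusions are homotopy equivalences. Hence an inclusion between members of different
systems is one too. Thus $\partial D_{r_0}$ is $\G_1$-homotopy equivalent to the
Borel--Serre boundary of $D$. The latter is covered by contractible closed faces whose
nerve is the building \cite[\S8.4]{BS}. This proves the first assertion. The terms of the
chain complex of the building are finite sums of modules $\ZZ[\G_1/\G_1\cap P]$.

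Let $H\lhd H'\subset\G_1$, and suppose $H'/H$ has a finite classifying space. Inducing a
finite free resolution shows that $\ZZ[\G_1/H']$ is built from $\ZZ[\G_1/H]$. We apply this
twice. The quotient $(\G_1\cap P)/\G_{N_P}$ is a torsion-free arithmetic group. If $u$ is a
primitive element of the center of $\G_{N_P}$, then $\G_{N_P}/\langle u\rangle$ is finitely
generated, torsion-free, and nilpotent. Both have finite classifying spaces.
\end{proof}

\begin{prop}\label{propRebuild}
For $U=\RR[\G/\G']$, the complex $C_\partial(U)$ is integrally $e^{Cr}$-equivalent to an
integral complex of total rank $N\,O(\e)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemBuilt}, the chain complex of $\partial D_{r_0}$ is homotopy equivalent to a
fixed iterated cone of shifts of complexes $\ZZ\G_1\xrightarrow{u-1}\ZZ\G_1$. By
Lemma~\ref{lemCone} it suffices to treat
\[
\Lambda\otimes\ZZ[\G/\G']\xrightarrow{\ u-1\ }\Lambda\otimes\ZZ[\G/\G']\ .
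\]
This is the cochain complex of a union of circles, one for each cycle of $u$ on $\G/\G'$.
The circles have $N$ edges in all, and $u$ transports the coefficients along each edge.

Let $L=\lceil e^r\rceil$. Coarsen a circle with $m$ edges to one with $\lceil m/L\rceil$
edges, each a union of at most $L$ old ones. The subdivision maps, their homotopies, and the
new differential are block matrices. Each row and column has $O(L)$ nonzero blocks, of the
form $\pm u^j$ with $|j|\le L$ or sums of two such. Since $u$ is unipotent, these matrices have
norm at most $L^C$.

The number of new edges is at most $N/L$ plus the number of cycles. This is at most
$2N/L+\sum_{j\le L}\fix(u^j)$. As $|u^j|\ll\log(2j)$, it is $N\,O(\e)$.
\end{proof}

\begin{lem}\label{lemCuspidal}
If $U^{\G_{N_P}}=0$ for every $P\ne G$, then $C_\partial(U)$ is acyclic.
\end{lem}

\begin{proof}
By Lemma~\ref{lemBuilt} it is enough to show that $H^*(\G_{N_P};E_\RR\otimes U)=0$. Since
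$\G_{N_P}$ acts unipotently on $E$, we may assume $E$ is trivial. Let $H$ be the kernel of
$\G_{N_P}$ on $U$. By Nomizu's theorem $H^*(H;U)=H^*(\mathfrak n_P)\otimes U$, and $\G_{N_P}/H$
acts through the second factor only. So there are no invariants.
\end{proof}

\section{The Vanishing Theorem with Bounds}
\label{sectVanishing}
Let $\Omega_r(U)$ be the complex of $L^2$-forms on $\G_1\back D_r$ with values in
$E_\RR\otimes U$ whose differential is in $L^2$. We give it the graph norm. Its Laplacian is the
absolute one, and a coexact eigenform with eigenvalue $\lambda$ is a singular vector for $d$ with
singular value $(\lambda/(1+\lambda))^{1/2}$. For $U=\RR[\G/\G']$, the corresponding complex of $M'$
is the subcomplex of $\G/\G_1$-invariants, up to a constant factor in the norm.

The following lemma is a form of the $L^2$ de Rham theorem; compare \cite{Dodziuk}.

\begin{lem}\label{lemDeRham}
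There is a $C$-equivalence $W\colon C(U)\to\Omega_{r_0}(U)$, with $C$ independent of $U$, which
takes $C_c(U)$ to smooth forms supported in the interior of $M_1$. Consequently $C(U)$ is
$e^{Cr}$-equivalent to $\Omega_r(U)$.
\end{lem}

\begin{proof}
Form the \v Cech--de Rham double complex for the cover of $M_1$ by the open stars of the vertices.
The augmented rows are contracted by a smooth partition of unity subordinate to this cover. A
nonempty intersection of stars is the star of a simplex, and its interior is bi-Lipschitz to a convex
set. On it the $L^2$ Poincar\'e lemma holds with a bounded homotopy \cite{IL}, and the local system
$U$ is isometrically trivial. So the augmented columns are contracted with bounds independent of $U$.

The usual zig-zag now gives the equivalence. The map $W$ is the Whitney map, which sends a cochain
carried by one simplex to a smooth form supported in the open star of that simplex. This star misses
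the boundary if the simplex is not contained in the boundary. The last assertion follows from
Lemma~\ref{lemStretch}.
\end{proof}

\begin{cor}\label{corRegulators}
For any $E$ we have $|\log R^q_{\mathrm{an}}-\log R^q(\G')|\ll r\,b_q$.
\end{cor}

\begin{proof}
Let $U=\RR[\G/\G']$. We compare two norms on $H^q(\G;E_\RR\otimes U)$ by restricting to $\G_1$.
Restriction multiplies the harmonic norm by a constant. It distorts the norm coming from $F_\bullet$
by a bounded factor, since averaging over $\G/\G_1$ is a left inverse. Over $\G_1$, the resolution
$F_\bullet$ is homotopy equivalent to the chain complex of $D_{r_0}$. By Lemma~\ref{lemDeRham}, the two
norms therefore agree up to a factor $e^{Cr}$.
\end{proof}

\subsection{}
\label{ssectGap}
Let $E$ be strongly acyclic. The estimate of Raghunathan on which the vanishing theorem of
\cite{Saper} rests states that
\begin{equation}\label{eqGap}
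\|d\eta\|^2+\|d^*\eta\|^2\ge\lambda_0\|\eta\|^2
\end{equation}
for compactly supported $E$-valued forms $\eta$ of any degree; see also \cite[Lemma~4.1]{BV}. Here
$\lambda_0>0$ is the least eigenvalue of a fixed algebraic operator. So \eqref{eqGap} holds with the same
constant on $D$ and on all its quotients, and hence with coefficients in $E_\RR\otimes U$. In particular
$k_q(t)\ll e^{-\lambda_0t}$ for $t\ge1$.

\begin{prop}\label{propDominate}
If $E$ is strongly acyclic, then $C(U)$ is $C$-dominated by $C_\partial(U)$, with $C$ independent of
$U$.
\end{prop}

\begin{proof}
The manifold $\G_1\back D$ is complete. So by \eqref{eqGap} its $L^2$-complex is contracted by
$d^*\Delta^{-1}$, which is bounded in the graph norm in terms of $\lambda_0$. Let $j\colon C_c(U)\to C(U)$
be the inclusion. By Lemma~\ref{lemDeRham}, $Wj$ factors through this contractible complex, by extension by
zero followed by restriction. Hence $j=dh+hd$ with $\|h\|\le C$.

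Let $\rho\colon C(U)\to C_\partial(U)$ be restriction, let $e$ be extension by zero in the opposite
direction, and let $p$ be the projection onto $C_c(U)$. Thus $jp+e\rho=1$. Define $\partial$ by
$de-ed=j\partial$. Then $d\partial+\partial d=0$ and $\partial\rho=pd-dp$. It follows that
$\beta=e-h\partial$ is a chain map and that
\[
1-\beta\rho=jp+h(pd-dp)=d(hp)+(hp)d\ .\qedhere
\]
\end{proof}

\begin{cor}\label{corSmall}
If $E$ is strongly acyclic, there is a constant $A$ such that the eigenvalues of $\Delta_q$ on $M'$ satisfy
\[
\sum_{0<\lambda<e^{-Ar}}\log(1/\lambda)=N\,O(\e)\ .
\]
\end{cor}

\begin{proof}
Let $U=\RR[\G/\G']$. By Lemma~\ref{lemDeRham} and Propositions~\ref{propDominate} and~\ref{propRebuild},
$\Omega_r(U)$ is $e^{Cr}$-dominated by an integral complex of rank $N\,O(\e)$. Apply Lemma~\ref{lemSmall}
to $d^{q-1}$ and $d^q$.
\end{proof}

\specialsection*{Part III. Torsion}

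\section{Approximation of Reidemeister Torsion}
\label{sectApproximation}

\begin{thm}\label{thmApprox}
Let $E$ be strongly acyclic. For every torsion-free $\G'\subset\G$ of finite index and every $r\ge r_0$, we
have $b_q=N\,O(\e)$ and
\[
\frac1{\vol X'}\Bigl(\tor(\G')+\sum_q(-1)^q\log R^q(\G')\Bigr)=t^{(2)}(E)+O(\e)\ .
\]
In particular the left-hand side tends to $t^{(2)}(E)$ along every Farber sequence.
\end{thm}

\begin{proof}
By Proposition~\ref{propHeat} and \S\ref{ssectGap}, we have $b_q\le\theta_q(r)=N\,O(\e)$. Then \eqref{eqI}
and Corollary~\ref{corSmall} give $I_q=N\,O(\e)$. Proposition~\ref{propHeat} also gives
\[
Z_r(\theta_q-b_q)=\vol(X')Z_r(k_q)+N\,O(\e)\ .
\]
The quantity $Z_r(k_q)$ differs from the corresponding term of \eqref{eqLtwo} by
$\int_r^\infty k_q\,dt/t\ll e^{-\lambda_0r}$. So by \eqref{eqT},
$\log T(M')=\vol(X')\,t^{(2)}(E)+N\,O(\e)$. Now apply \eqref{eqCM} and Corollary~\ref{corRegulators}. For the
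last assertion, pass to the limit along the sequence with $r$ fixed, and then let $r\to\infty$.
\end{proof}

\section{Regulators}
\label{sectRegulators}

\subsection{}
Let $U=\RR[\G/\G']$. Its \emph{non-cuspidal part} $U_0$ is the sum of the subspaces $U^{\G_{N_P}}$ over all
proper parabolic $\QQ$-subgroups $P$. It is stable under $\G$, since $\G_1$ is normal. Put
\[
\kappa(\G')=\dim U_0/N\ .
\]

\begin{thm}\label{thmRegulator}
If $E$ is strongly acyclic, then $|\log R^q(\G')|\ll\kappa(\G')N+b_q\log N$.
\end{thm}

\begin{proof}
By Lemma~\ref{lemCuspidal} and Proposition~\ref{propDominate}, $H^*(\G_1;E_\RR\otimes U_0^\perp)=0$. The same
then holds for $\G$. Thus $H^q(\G;E_\RR\otimes U)=H^q(\G;E_\RR\otimes U_0)$ isometrically.

The space $U_0$ is spanned by characteristic functions of orbits of the groups $\G_{N_P}$. These are integral
vectors of length at most $\sqrt N$. So $\Sigma_0=\ZZ[\G/\G']\cap U_0$ is a lattice in $U_0$. Its dual
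$\Sigma_0^*$ is the orthogonal projection of $\ZZ[\G/\G']$ to $U_0$. The maps
$\Sigma_0\to\ZZ[\G/\G']\to\Sigma_0^*$ give
\[
R^q(\Sigma_0^*)\le R^q(\G')\le R^q(\Sigma_0)\ .
\]
It is therefore enough to prove the bound for $R^q(Y)$, where $Y$ is $\Sigma_0$ or $\Sigma_0^*$.

Recall the canonical filtration of a Euclidean lattice \cite{Grayson}. The \emph{slope} of a lattice is its
$\log\covol$ divided by its rank. A lattice is \emph{semistable} if it has no sublattice of smaller slope. There
is a unique filtration $0=Y_0\subset\dots\subset Y_k=Y$ by primitive sublattices whose quotients are semistable
with slopes $\mu_1<\dots<\mu_k$. The slopes of the dual lattice are the $-\mu_i$.

For $Y=\Sigma_0$ we have $\mu_1\ge0$, because Gram determinants are positive integers. We have
$\mu_k\le\frac12\log N$ by Hadamard's inequality, because $Y_k/Y_{k-1}$ is spanned over $\QQ$ by vectors of
length at most $\sqrt N$. So for either choice of $Y$ we have $|\mu_i|\le\frac12\log N$.

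By uniqueness the filtration is stable under $\G$. Multiply the norm by $e^{-\mu_i}$ on the orthogonal
complement of $Y_{i-1}$ in $\RR Y_i$, keeping these subspaces orthogonal. The new norm is again $\G$-invariant,
and it changes $\log R^q(Y)$ by at most $\frac12b_q\log N$. For the new norm, $Y$ is an extension of balanced
lattices and so is balanced.

The terms of $\Hom_\G(F_\bullet,\Lambda\otimes Y)$ are orthogonal sums of copies of $Y$. In degrees at most $d+1$,
the number of copies and the norms of the differentials are bounded. Lemma~\ref{lemLattice} now gives
$|\log R^q(Y)|\ll\rank Y=\kappa(\G')N$ for the new norm.
\end{proof}

\section{Principal Congruence Subgroups}
\label{sectCongruence}
In this section $G$ is simply connected and almost $\QQ$-simple, and $\G$ is a congruence subgroup. Let $\G(\ell)$
be the kernel of the action of $\G$ on $V_\ZZ/\ell V_\ZZ$. It is torsion-free for $\ell\ge3$. We take $\G_1$ to be
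a fixed neat subgroup of this form.

\begin{lem}\label{lemKappa}
We have $\kappa(\G(\ell))\ll e^{-c\,\omega(\ell)}$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the Zariski closure of $G$ in $\mathrm{GL}(V_\ZZ)$. By strong approximation there is a finite
set $\mathcal S$ of primes with the following properties. For $p\notin\mathcal S$ the group $\mathcal G$ is
semisimple over $\ZZ_p$. The closures of $\G$ and of $\G_1$ in the finite adelic group are products of
$\prod_{p\notin\mathcal S}\mathcal G(\ZZ_p)$ with groups supported at $\mathcal S$. Hence
\[
\G/\G(\ell)=Q_{\mathcal S}\times\prod_{p^k\|\ell,\ p\notin\mathcal S}\mathcal G(\ZZ/p^k)
\]
for some finite group $Q_{\mathcal S}$. A parabolic $\QQ$-subgroup $P$ extends to a parabolic subgroup scheme over
each such $\ZZ_p$. By strong approximation for $N_P$, the image of $\G_{N_P}$ contains $N_P(\ZZ/p^k)$.

Consider the subspace of $\CC[\mathcal G(\ZZ/p^k)]$ spanned by the invariants of unipotent radicals of proper
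parabolic subgroups. Let $\kappa(p^k)$ be its dimension divided by $\#\mathcal G(\ZZ/p^k)$. Then
$\kappa(\G(\ell))\le\prod\kappa(p^k)$. Let $w$ be the order of the absolute Weyl group. It suffices to show that
\begin{equation}\label{eqLocal}
1-\kappa(p^k)\ge(1-o(1))/w\qquad\text{as $p\to\infty$, uniformly in $k$.}
\end{equation}

Let $T$ be an anisotropic maximal torus of $\mathcal G$ over $\FF_p$, for instance a twisted Coxeter torus. Put
$a=\#\mathcal G(\FF_p)$ and $a_T=\#T(\FF_p)$, and let $a'$ be the part of $a$ prime to $p$. Then
$a'^2/(a\,a_T)\to1$.

Suppose $k=1$. All but $o(a_T)$ characters of $T(\FF_p)$ are in general position. Such a character gives an
irreducible cuspidal representation of dimension $a'/a_T$, and at most $w$ characters give the same one
\cite[Thms.~6.8, 7.1, 8.3]{DL}. The isotypic components of these representations have total dimension at least
$(1-o(1))(a_T/w)(a'/a_T)^2$. They contain no vector fixed by a unipotent radical. This proves \eqref{eqLocal}.

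Suppose $k\ge2$. The kernel of $\mathcal G(\ZZ/p^k)\to\mathcal G(\ZZ/p^{k-1})$ is $\mathfrak g(\FF_p)$. For large $p$
the Killing form identifies its characters with elements $y\in\mathfrak g(\FF_p)$. All the eigenspaces of this kernel
in the regular representation have the same dimension. A vector fixed by $N_P(\ZZ/p^k)$ has components only for $y$
in $\mathfrak n_P^\perp$, which is the Lie algebra of $P$.

A regular element of the Lie algebra of $T$ lies in no proper parabolic subalgebra over $\FF_p$. Otherwise its
centralizer $T$ would lie in the parabolic subgroup, and would have a nontrivial character over $\FF_p$. The conjugates
of these regular elements form a proportion at least $(1-o(1))/w$ of $\mathfrak g(\FF_p)$. This proves \eqref{eqLocal}.
\end{proof}

\begin{thm}\label{thmLimit}
Let $G$ be simply connected and almost $\QQ$-simple, let $\G$ be a congruence subgroup, and let $E$ be strongly acyclic.
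Then for $\ell\ge3$,
\[
\frac{\tor(\G(\ell))}{\vol(\G(\ell)\back D)}=t^{(2)}(E)+O(e^{-c\,\omega(\ell)})\ .
\]
\end{thm}

\begin{proof}
We may assume that $\ell$ is large. A nontrivial element of $\G(\ell)$ has a matrix entry of absolute value at least
$\ell-1$. Since $\G(\ell)$ is normal, it follows that $f(R)=0$ for $R\le c\log\ell$. Take $r$ to be a small multiple of
$\log\ell$, so that $O(\e)=O(\ell^{-c})$. Also $\log N\ll\log\ell$.

Theorem~\ref{thmApprox} gives $b_q\ll N\ell^{-c}$. By Theorem~\ref{thmRegulator} and Lemma~\ref{lemKappa},
\[
|\log R^q(\G(\ell))|\ll N\bigl(e^{-c\,\omega(\ell)}+\ell^{-c}\bigr)\ .
\]
Insert this in Theorem~\ref{thmApprox} and use $\ell\ge2^{\omega(\ell)}$.
\end{proof}

\section{Application: Trivial Coefficients for $\SL_3(\ZZ)$}
\label{sectTrivial}
Now let $G=\SL_3$ and $\Lambda=\ZZ$, and let $\G=\G_1$ be neat. Thus $d=5$. In place of \S\ref{ssectGap} we use Olbrich's
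computation \cite[Thm.~1.1]{Olbrich}. For $q\ne2,3$ the Laplacian on $q$-forms on $D$ has a spectral gap, so that
$k_q(t)\ll e^{-ct}$ for $t\ge1$. For $q=2,3$ we have $k_q(t)\ll t^{-c}$.

\begin{thm}\label{thmTrivial}
For every sequence $(\G_n)$ of distinct subgroups of finite index in $\G$,
\[
\limsup_{n\to\infty}\frac{\log\#H_2(\G_n;\ZZ)_{\tors}}{\vol(\G_n\back D)}\le t^{(2)}(\QQ)\ .
\]
\end{thm}

\begin{proof}
Every such sequence is Farber \cite{Seven}. Write $\G'=\G_n$, $U=\RR[\G/\G']$, and $b=\sum b_q$. By
Proposition~\ref{propHeat}, $b_q\le\theta_q(r)\ll Nr^{-c}+N\,O(\e)$ for every $r$. Hence $b=o(N)$ as $n\to\infty$.

We use two integral models for $C(U)$. First, $\G$ has a finite classifying space and cohomological dimension $3$
\cite{BS}. So $\ZZ$ has a finite free resolution of length $3$, and $C(U)$ is integrally $C$-equivalent to a complex $B_1$
which vanishes in degrees above $3$.

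Second, the building is a connected graph. By Lemma~\ref{lemBuilt}, the pair $(D_{r_0},\partial D_{r_0})$ has no homology in
degrees $0$ and $1$. So its chain complex is homotopy equivalent to a finite free complex in degrees at least $2$. Now $C(U)$
is the cone of a map $C_\partial(U)[-1]\to C_c(U)$. By Proposition~\ref{propRebuild} and Lemma~\ref{lemCone}, it is integrally
$e^{Cr}$-equivalent to a complex $B_2$ whose terms in degrees $0$ and $1$ have rank $N\,O(\e)$.

By Lemma~\ref{lemDeRham}, both $B_1$ and $B_2$ are $e^{Cr}$-equivalent to $\Omega_r(U)$. Apply Lemma~\ref{lemSmall} with $B_2$ to
$d^0$ and $d^1$, and with $B_1$ to $d^3$ and $d^4$. Together with \eqref{eqI} and Proposition~\ref{propHeat}, this gives
$I_q=N\,O(\e)$ for $q=0,1,4,5$.

Let $J_q\ge0$ be the contribution of the coexact forms to $I_q$, so that $I_q=J_{q-1}+J_q$. All the $J_q$ except $J_2$ are
$N\,O(\e)$. Therefore
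\[
\frac12\sum_q(-1)^qqI_q=-\tfrac12J_2+N\,O(\e)\le N\,O(\e)\ .
\]
By \eqref{eqT} and Proposition~\ref{propHeat},
\begin{equation}\label{eqUpper}
\log T(M')\le\vol(X')\,t^{(2)}(\QQ)+O(Nr^{-c})+N\,O(\e)+O(rb)\ .
\end{equation}

The cohomology of $\G'$ is torsion-free in degrees $0$ and $1$, and zero in degrees above $3$. Also
$H^3_{\tors}\cong H_2(\G';\ZZ)_{\tors}$. So \eqref{eqCM} reads
\[
\log\#H^3_{\tors}=\log T(M')+\log\#H^2_{\tors}
-\log R^0_{\mathrm{an}}+\log R^1_{\mathrm{an}}-\log R^2_{\mathrm{an}}+\log R^3_{\mathrm{an}}\ .
\]
With an error $O(rb)$ we may compute each regulator in either model. Lemma~\ref{lemLattice}, applied to $B_2$, shows that each of
\[
\log\#H^2_{\tors}\ ,\qquad-\log R^0\ ,\qquad\log R^1\ ,\qquad-\log R^2
\]
is at most $N\,O(\e)$. In $B_1$ every $3$-cochain is a cocycle, so the same lemma gives $R^3\le1$. Thus $\log\#H^3_{\tors}$
satisfies the bound \eqref{eqUpper}. Divide by $\vol X'$, let $n\to\infty$, and then let $r\to\infty$.
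\end{proof}

\end{document}
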